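\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollaries}{Corollaries}
\newtheorem*{theoreme}{Théorème}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\tM}{\widetilde M}
\DeclareMathOperator{\vol}{vol}
\begin{document}

\noindent\textbf{Géométrie algébrique/Algebraic geometry}

\bigskip
\noindent{\large\textbf{Uniqueness of the Complex Hyperbolic Structure for
Moduli of Cubic Surfaces}}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent\textbf{Abstract.}
Allcock, Carlson and Toledo constructed an incomplete complex hyperbolic
structure on the moduli space $M$ of marked cubic surfaces. We prove that there
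is no other. Their period map is the only equivariant holomorphic map of rank
at least three from the universal cover of $M$ to $B^4$, whatever the
monodromy. Among equivariant holomorphic maps to balls of all dimensions, it is
the unique one of largest volume. The dimension in the first statement is
sharp: we construct a one-parameter family of equivariant immersions into $B^5$.

\bigskip
\noindent\textbf{Unicité de la structure hyperbolique complexe pour les modules
des surfaces cubiques}

\medskip
\noindent\textbf{Résumé.}
L'espace des modules des surfaces cubiques marquées ne porte qu'une structure
hyperbolique complexe. Son application des périodes est aussi l'unique
application holomorphe équivariante de volume maximal vers une boule de
dimension quelconque.

\section*{Version française abrégée}

Soit $f:\tM\to B^4$ l'application des périodes d'Allcock, Carlson et Toledo,
relevée au revêtement universel. La contraction d'une des $27$ droites définit
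une application $q_\ell:M\to M_{0,5}$.

\begin{theoreme}
Soit $g:\tM\to B^n$ une application holomorphe équivariante. Si $n\le4$, alors
$g$ se factorise par l'une des $q_\ell$, ou bien $g=f$ à isométrie près. Pour
tout $n$, on a $\vol(g)\le\vol(f)$, avec égalité seulement si $g$ est la
composée de $f$ et d'un plongement totalement géodésique. Il existe une famille
à un paramètre d'immersions équivariantes dans $B^5$, deux à deux non
équivalentes.
\end{theoreme}

\noindent
Le premier énoncé repose sur l'étude de trois sous-groupes de $\pi_1(M)$ qui
commutent entre eux, le deuxième sur la négativité du fibré normal du diviseur
nodal. Les exemples proviennent de systèmes locaux de rang un sur le
complémentaire de huit droites.

\section{Main results}

Allcock, Carlson and Toledo \cite{ACT1,ACT2} identified the moduli space $M$ of
marked cubic surfaces with $(B^4-\HH)/\Gamma_0$, where $\Gamma_0$ is an
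arithmetic group generated by complex reflections and $\HH$ is the union of
their mirrors. The resulting complex hyperbolic structure is incomplete, and
incomplete structures need not be rigid. For example, the moduli space $M_{0,5}$
of marked quartic del Pezzo surfaces carries a four-parameter family of them
\cite{DM}.

Put $\pi=\pi_1(M)$, let $f:\tM\to B^4$ be the period map on the universal
cover, and let $\rho_0$ be its monodromy. Call $g:\tM\to B^n$
\emph{equivariant} if it is so for some homomorphism $\rho:\pi\to PU(n,1)$. We
assume nothing about discreteness, symmetry, or behavior at infinity. Each of
the $27$ lines $\ell$ can be contracted, and this gives a map
$q_\ell:M\to M_{0,5}$.

\begin{theorem}
Let $g:\tM\to B^n$ be an equivariant holomorphic map.
\begin{enumerate}
\item[(a)] If $n\le 4$, then either $g$ factors through the lift of some
$q_\ell$, or $n=4$ and $g=f$ up to an automorphism of $B^4$.
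\item[(b)] For every $n$ one has $\vol(g)\le\vol(f)$. Equality holds if and only
if $g$ is $f$ followed by a totally geodesic holomorphic embedding $B^4\to B^n$.
\item[(c)] The bound in (a) is sharp. For $0<x<1/3$ there is an equivariant
holomorphic immersion $g_x:\tM\to B^5$ whose image lies in no hyperplane, and no
two of the $g_x$ differ by an automorphism of $B^5$.
\end{enumerate}
\end{theorem}

\noindent Part (a) rests on a statement about the fundamental group alone.

\begin{theorem}
Let $\rho:\pi\to PU(n,1)$ be irreducible, with $1\le n\le4$. Then either $\rho$
factors through some $q_{\ell*}:\pi\to\pi_1(M_{0,5})$, or $n=4$ and $\rho$ is
conjugate to $\rho_0$ or to its complex conjugate.
\end{theorem}

\begin{corollaries}
(1) Up to scale, $M$ has exactly one Kähler metric of constant negative
holomorphic sectional curvature. (2) If $\Lambda\subset PU(4,1)$ is discrete,
then every holomorphic orbifold map $M\to B^4/\Lambda$ which somewhere has rank
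at least three is the period map followed by a covering
$B^4/\Gamma_0\to B^4/\Lambda$. (3) For the moduli orbifold of unmarked smooth
cubic surfaces, the period map is the only nonconstant equivariant holomorphic
map to $B^4$, up to automorphisms of $B^4$.
\end{corollaries}

\noindent\textbf{Remarks.}
(1) Farb \cite{Fa} proposed that period maps should be unique, and that this
should be proved by first classifying homomorphisms of fundamental groups. We
follow that plan. Baldi, Farb, Javanpeykar and Stover \cite{BFJS} proved that
the unmarked moduli orbifold has no nontrivial automorphisms and that the kernel
of its monodromy is characteristic. Global rigidity of period maps is also the
subject of \cite{DSS}. The differential equation satisfied by $f$ was found in
\cite{SY}. For pure braid groups and $PU(2,1)$, see \cite{BLM}.

(2) Inequalities like (b) are known for representations of lattices
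\cite{Co,KM}. They do not apply here, since $\rho$ need not factor through
$\Gamma_0$ and $g$ may have smaller cone angles than $f$.

(3) We do not classify all equivariant maps to $B^n$ for $n\ge5$, and we do not
know whether Corollary (3) holds for such $n$.

\medskip
We now fix the terminology. The ball $B^n$ is the set of negative lines for a
hermitian form $h$ of signature $(n,1)$ on $\C^{n+1}$. Its Kähler form is
$\omega=-dd^c\log(1-|z|^2)$, where $dd^c=\frac{i}{2\pi}\partial\bar\partial$,
and $\vol(g)=\int_M(g^*\omega)^4$. We call $\rho$ \emph{irreducible} if it
preserves no proper nonzero subspace of $\C^{n+1}$ and no pair of points of
$\partial B^n$. The second condition matters only for $n=1$. A
\emph{reflection} is an element of $U(n,1)$ which fixes $r^\perp$ pointwise and
multiplies $r$ by a scalar $\mu\neq1$, where $h(r,r)=1$. We call $r$ its
\emph{normal}. We identify a reflection with its image in $PU(n,1)$.

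A marking of a cubic surface presents it as the blowup of $\PP^2$ at points
$p_1,\dots,p_6$, no three on a line and not all on a conic. Thus $M$ is a
Zariski open subset of $\C^4$. We write $e_0,\dots,e_6$ for the usual basis of
the Picard group. The Weyl group $W$ of $E_6$ acts on $M$ and permutes the
$q_\ell$ transitively. The contraction of the line $e_i$ forgets $p_i$.

\section{Local fundamental groups}

We take roots up to sign, and call a subsystem of type $A_2$ a \emph{triangle}.
Write $\alpha_0=2e_0-e_1-\dots-e_6$, $ij=e_i-e_j$ and $ijk=e_0-e_i-e_j-e_k$.
With distinct letters denoting distinct indices, the triangles are
\begin{equation}\label{tri}
\{\alpha_0,ijk,lmn\},\qquad \{ij,jk,ik\},\qquad \{ij,ikl,jkl\}.
\end{equation}
Each lies in a unique subsystem $3A_2$. For a triangle of the first kind, the
other two summands are $\{ij,jk,ik\}$ and $\{lm,mn,ln\}$.

Let $S_0$ be the marked minimal resolution of a cubic surface with rational
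double points, and let $R$ be the root system spanned by its $(-2)$-curves.
Every parabolic subsystem occurs, that is, every subsystem spanned by part of a
root basis. So does every $3A_2$, from the surface $xyz=w^3$. By the theory of
simultaneous resolution \cite{BW}, the base of the versal deformation of $S_0$
is locally the product of the reflection representation of $W(R)$ and a smooth
factor. The smooth cubic surfaces are the fibers off the mirrors. Hence the pure
Artin group $P(R)$ maps to $\pi$, and we call its image a \emph{local group of
type $R$}. By openness of versality, the parabolic subgroups of $P(R)$ map onto
local groups of the corresponding types.

For parabolic $R$ the local groups of type $R$ form one conjugacy class. Indeed,
changing the marking by $W(R)$ does not change the image. After applying $W$ we
may therefore suppose that the $(-2)$-curves are prescribed members of the
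standard root basis. The surfaces in question are then the blowups in which
certain $p_{i+1}$ are infinitely near $p_i$, and possibly $p_1,p_2,p_3$ are
collinear. They form an irreducible family.

For a root $\alpha$ we obtain in this way a conjugacy class of meridians, the
\emph{twists of type $\alpha$}. The local group of a triangle is a quotient of
the pure braid group $P_3$. It is generated by twists $a,b,c$, one for each
root, with $abc$ central. So if two of $a,b,c$ commute in some quotient, that
quotient is abelian. A local group of type $3A_2$ is generated by local groups
of its three triangles, and these commute with one another.

Next we describe $M$ by points on a line; compare \cite{DGK}. Projection from
$p_6$ defines an involution of the conic $Q$ through $p_1,\dots,p_5$, and this
involution determines $p_6$. Choose a coordinate on $Q$ in which it is
$z\mapsto-z$. Then
\begin{equation}\label{model}
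M=\{(z_1,\dots,z_5)\in(\PP^1)^5:\ z_i\ne\pm z_j\text{ for }i\neq j\}
\big/\{z\mapsto cz^{\pm1}\}.
\end{equation}
Blowing up the points successively extends the family of surfaces across the
divisors $z_i=z_j$ and $z_i=-z_j$. These are the pullbacks, with multiplicity
one, of the mirrors of $ij$ and $ij6$.

Forgetting $z_3$ is a smooth surjection $M\to M'$ with connected fibers. By
\cite[Lemma 1.5]{No} the map $\pi\to\pi_1(M')$ is onto, and its kernel $F$ is the
image of the fundamental group of a general fiber
\[
\Phi=\PP^1-\{\pm z_1,\pm z_2,\pm z_4,\pm z_5\}.
\]
We call $F$ and its transforms under $W$ the \emph{fiber groups}. They are normal
in $\pi$ and generated by twists. The point $z=0$ of $(\PP^1)^5$ represents a
surface of type $D_5$. By scaling, its local group contains all loops along
which the $z_i$ stay finite, and so it contains $F$. Consequently \emph{a local
group of type $E_6$ contains a fiber group}.

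\begin{lemma}\label{gen}
Let $R\ne R'$ be triangles containing a root $\alpha$. There are a twist $\tau$
of type $\alpha$ and local groups $G,G'$ of types $R,R'$, both containing
$\tau$, such that $G$, $G'$ and the centralizer of $\tau$ generate a subgroup
containing a fiber group.
\end{lemma}

\begin{proof}
The group $S_6$ is doubly transitive on the ten triangles through $\alpha_0$, so
$W$ is transitive on the triples $(\alpha,R,R')$. We may thus assume that they
correspond in \eqref{model} to the loci $z_1=z_2$, $z_1=z_2=z_3$ and
$z_1=z_2=-z_3$. Take $z_1,z_2$ in a small disk $\Delta$ about $1$, and the other
points outside $\pm\Delta$. Let $\tau$ turn $z_1,z_2$ about each other within
$\Delta$.

By van Kampen's theorem, $\pi_1(\Phi)$ is generated by the fundamental groups of
$\Phi_0=\Phi-(\Delta\cup-\Delta)$, of $\Phi\cap\Delta$ and of $\Phi\cap-\Delta$.
Here the last two are joined to the base point by paths in $\Phi_0$. The first
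group commutes with $\tau$. The second lies in the group $G$ of motions of
$z_1,z_2,z_3$ in $\Delta$. The third lies in the group $G'$ of motions of
$z_1,z_2,-z_3$ in $\Delta$.
\end{proof}

\section{Commuting groups of isometries}

We need two facts about $PU(n,1)$. The second is in the spirit of the dimension
bounds for products of nonabelian linear groups in \cite{KS}. It explains why
four is the critical dimension.

\begin{lemma}\label{normal}
Let $\rho$ be irreducible, and let $H$ be a nontrivial normal subgroup of
$\rho(\pi)$. Then $H$ fixes no point of the closed ball and has trivial
centralizer in $PU(n,1)$.
\end{lemma}

\begin{proof}
If $H$ had fixed points in $B^n$, they would form a proper invariant subball. So
$H$ is unbounded and fixes at most two boundary points. These form an invariant
set, so there are none. The limit set of $H$ is nonempty and invariant. Hence it
has at least three points and spans $\C^{n+1}$. An element of the centralizer
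fixes it pointwise. Its eigenvalues on two distinct null lines satisfy
$\mu\bar\mu'=1$, so they are all equal and the element is scalar.
\end{proof}

\begin{lemma}\label{three}
Let $G_1,G_2,G_3$ be nonabelian subgroups of $PU(n,1)$ which commute with one
another, where $n\le4$. Then $n=4$, the $G_i$ contain no loxodromic element, and
they fix a null line $\C\xi$. Moreover, for each $i$ there is a two-dimensional
subspace $\Pi_i$, with $\xi\in\Pi_i\subset\xi^\perp$, such that every nontrivial
elliptic element of $G_i$ is a reflection with normal in $\Pi_i$.
\end{lemma}

\begin{proof}
If $U(d)$ contains $m$ nonabelian subgroups which commute with one another, then
$d\ge2m$. This holds because irreducible representations of a product are tensor
products, and $2^k\ge2k$. In particular the $G_i$ are not all bounded. The
centralizer of a loxodromic element lies in $\R\times U(n-1)$ and $n-1<4$, so no
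$G_i$ contains such an element. An unbounded $G_i$ therefore fixes a unique
boundary point $\C\xi$. All three groups fix this point, and they lift to the
stabilizer of the vector $\xi$.

This stabilizer is a central extension by $\R$ of the group of unitary affine
motions of $E=\xi^\perp/\C\xi$. The commutator of the translations by $v$ and $v'$
is a fixed nonzero multiple of $\operatorname{Im}h(v,v')$. Decompose the linear
action of $G_1\times G_2\times G_3$ as
\[
E=E_0\oplus E_1\oplus E_2\oplus E_3\oplus E_* .
\]
Here $E_0$ is the fixed part, $E_i$ is the sum of the irreducible summands on
which $G_i$ alone acts nontrivially, and $E_*$ is the sum of the others. The
groups lie in the central product of the extensions attached to these five
summands, so commutators can be computed one summand at a time.

The translation parts form a cocycle. By the Künneth formula there is no first
cohomology with values in $E_*$, so after a change of origin the action on $E_*$
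is linear. For $j\ne i$, the translation part in $E_i$ of an element of $G_j$ is
fixed by $G_i$, hence is zero. Thus only $E_0$ can contribute to a commutator
between $G_i$ and $G_j$. It follows that the real subspaces $T_i\subset E_0$
spanned by the translations of the $G_i$ are mutually orthogonal for
$\operatorname{Im}h$.

Since $G_i$ is nonabelian, either $T_i$ is not isotropic, or $E_i\ne0$, or $G_i$
is nonabelian on $E_*$. Suppose that the first happens for $m_0$ indices and the
last for $m_*$. Then $\dim E_0\ge m_0$ and $\dim E_*\ge 2m_*$, so
\[
3\ge n-1\ge m_0+\sum_{i=1}^3\dim E_i+\dim E_*\ge 3+m_* .
\]
Hence $n=4$, $m_*=0$, $E_*=0$, and $\dim E_i\le1$ for $i=1,2,3$. A nontrivial
elliptic element of $G_i$ fixes $\xi$ and a negative vector, and acts on their
orthogonal complement as it does linearly on $E$. So it is a reflection whose
normal lies in the preimage $\Pi_i$ of $E_i$. If $E_i=0$ there is no such
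element, and any $\Pi_i$ will do.
\end{proof}

\section{Rigidity of the monodromy}

We now prove Theorem 2.

\medskip\noindent\emph{Step 1: representations which kill a fiber group.}
By symmetry suppose that $\rho(F)=1$, so that $\rho$ is a representation of
$\pi_1(M')$. Fix $p_1,p_2,p_4,p_5$ in the plane. A point of $M'$ is a pair
$(Q,p_6)$, where $Q$ is a smooth conic through the four points and $p_6$ lies on
a different smooth conic $Q'$ through them and is not one of the four. Thus $M'$
is a fiber product, over the space of conics $Q'$, of two fiber bundles. Their
total spaces are the space of points $p_6$ and the space of pairs $(Q,Q')$. The
kernels of the two projections are commuting normal subgroups of $\pi_1(M')$. By
Lemma \ref{normal}, $\rho$ kills one of them.

The first projection is the map which forgets $p_3$. The second records the five
singular fibers of the conic bundle $|2e_0-e_1-e_2-e_4-e_5|$, that is, the five
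tritangent planes through the line $\ell=e_0-e_3-e_6$. It is classical that these
five points of $\PP^1$ are projectively equivalent to the five singular quadrics
in the pencil defining the quartic del Pezzo surface obtained by contracting
$\ell$. So in both cases $\rho$ factors through some $q_\ell$.

\medskip
From now on we assume that $\rho$ kills no fiber group. Call a root
\emph{trivial} if $\rho$ kills its twists. Call a triangle \emph{abelian} if its
local groups have abelian image. A triangle containing a trivial root is abelian.

\medskip\noindent\emph{Step 2: few triangles are abelian.}
If $R$ and $R'$ in Lemma \ref{gen} are both abelian, then $\rho(\tau)$
centralizes the image of a fiber group. By Lemma \ref{normal} it is trivial. Thus
\begin{equation}\label{one}
\text{a nontrivial root lies in at most one abelian triangle.}
\end{equation}

At most one root is trivial. Indeed, suppose that $\alpha_0$ is, and apply
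\eqref{one} to the list \eqref{tri}. If $ij$ is trivial then so is $ikl$, and if
$ikl$ is trivial then so is $jkl$. A second trivial root would therefore make all
the $ijk$ trivial, and then all the $ij$. This is impossible, since fiber groups
are generated by twists.

Now suppose that $\alpha_0$ is nontrivial. At most one of the ten triangles
through it is abelian. Each root $ij$ lies in at most one abelian triangle
$\{ij,jk,ik\}$, except that a trivial one lies in four. So at most $(14+4)/3=6$
triangles of this kind are abelian. By symmetry, every nontrivial root lies in at
least three subsystems $3A_2$ none of whose triangles is abelian. Lemma
\ref{three} applies to these, and in particular $n=4$.

\medskip\noindent\emph{Step 3: nontrivial twists map to reflections.}
Let $\alpha$ be nontrivial. In Lemma \ref{gen} take $R$ and $R'$ from two of the
subsystems just found. By Lemma \ref{three}, $\rho(\tau)$ is a reflection or is
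parabolic, and each of $\rho(G)$, $\rho(G')$ fixes a boundary point. If
$\rho(\tau)$ were parabolic, both points would be its unique fixed point, which
its centralizer fixes too. A fiber group would then fix this point, contrary to
Lemma \ref{normal}.

From now on we use the same letter for a twist and its image. Let $a,b,c$ be the
generators for a nonabelian triangle. No two commute, so no two of their normals
are proportional or orthogonal. The central element $abc$ preserves the lines
$\C r_a$ and $\C r_b$. Hence $c$ preserves their span. Since $r_c$ is not
orthogonal to this span, it lies in it:
\begin{equation}\label{span}
r_c\in\C r_a+\C r_b .
\end{equation}

\noindent\emph{Step 4: no triangle is abelian.}
View $P(A_3)$ as the pure braid group of four points in convex position. Let
$t_I$ be the full twist of the points in $I\subset\{1,2,3,4\}$, and let $r_{ij}$
be the normal of $t_{ij}$ when this is nontrivial.

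Suppose that some triangle is abelian. If there is a trivial root, choose a
triangle containing it. Embed the triangle in an $A_3$ so that its twists are
$t_{12},t_{13},t_{23}$, with $t_{23}$ the trivial one if there is one. By
\eqref{one} the triangles on $\{1,2,4\}$ and $\{1,3,4\}$ are nonabelian. The
reflection $t_{12}$ commutes with $t_{13}$ and $t_{34}$, so $r_{13}$ and $r_{34}$
are eigenvectors for it. They are not orthogonal, so $t_{12}$ is scalar on their
span. This span contains $r_{14}$ by \eqref{span}. Hence $t_{12}$ commutes with
$t_{14}$, a contradiction.

Thus all twists are reflections, and Lemma \ref{three} applies to every triangle.
The normals of its generators span a degenerate plane $\Pi$ with radical $\C\xi$.
The product $abc$ fixes $\xi$ and has two other eigenlines in $\Pi$, so
\begin{equation}\label{id}
abc=1\quad\text{on }\Pi .
\end{equation}

\noindent\emph{Step 5: normals and eigenvalues.}
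Fix a homomorphism $P(E_6)\to\pi$ as in Section 2, and let
$\sigma_1,\dots,\sigma_6$ be the generators of the Artin group of $E_6$. A
\emph{frame} is a conjugate of $(\sigma_1^2,\dots,\sigma_6^2)$ under this Artin
group. The members of all frames generate $P(E_6)$.

Let $r_1,\dots,r_6$ be the normals of a frame. Adjacent nodes give
$|h(r_i,r_j)|=1$, because $\Pi$ is degenerate. Nonadjacent nodes give commuting
reflections, whose normals are orthogonal or proportional. Reflections with
proportional normals have the same centralizer, while no two nodes of the $E_6$
diagram have the same neighbors. So nonadjacent normals are orthogonal.

The diagram is a tree, so we can rescale to get $h(r_i,r_j)=1$ along every edge.
The Gram determinant of a $D_5$ subdiagram is then $-1$. Hence five of the
normals form a basis of $\C^5$, and the Gram matrix determines all six up to
$U(4,1)$.

Next let $t_{12},t_{23},t_{34}$ be an $A_3$ chain in a frame, and let $\mu_{ij}$
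be the eigenvalue of $t_{ij}$. By \eqref{span} the six $r_{ij}$ span a space of
dimension three. The reflections $t_{ij}$ therefore fix a common nonzero vector,
so the relations of $P_4$ hold among them exactly, and not only up to scalars. By
the lantern relation, $t_{1234}t_{12}$ is the product of $t_{123}$, $t_{124}$ and
$t_{34}$ in a suitable order. The first two factors fix $r_{12}$ by \eqref{id},
and the third fixes it by orthogonality. So
$t_{1234}r_{12}=\mu_{12}^{-1}r_{12}$, and likewise
$t_{1234}r_{34}=\mu_{34}^{-1}r_{34}$.

The central element $t_{1234}$ also has $r_{23}$ as an eigenvector, and $r_{23}$
is orthogonal to neither $r_{12}$ nor $r_{34}$. Hence $\mu_{12}=\mu_{34}$. Since
$W$ is transitive on orthogonal pairs, orthogonal roots have equal eigenvalues.
Any two roots are orthogonal to a common third, so all twists have the same
eigenvalue $\mu$. Taking determinants in \eqref{id} gives $\mu^3=1$.

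\medskip\noindent\emph{Step 6: conclusion.}
The representation $\rho_0$ is irreducible. It factors through no $q_\ell$, since
$f$ has rank four (see the second paragraph of Section 5). So Steps 2--5 apply to
it. After conjugating $\rho$, and replacing it by $\bar\rho$ if necessary, we may
assume that $\rho$ and $\rho_0$ agree on one frame.

Suppose that they agree on the frame $(w\sigma_i^2w^{-1})$, and replace $w$ by
$w\sigma_j^{\pm1}$. The members which change are those adjacent to $j$. Each is
replaced by a twist $c$ which, together with the old members $a,b$ at the nodes
$i,j$, generates the local group of a triangle, with $abc$ or $bac$ central. By
\eqref{span} and \eqref{id} the reflection $c$ is determined by $a$ and $b$. So
$\rho$ and $\rho_0$ agree on every frame, hence on $P(E_6)$, hence on a fiber
group $F$. For $\gamma\in\pi$ the element $\rho(\gamma)^{-1}\rho_0(\gamma)$
centralizes $\rho(F)$, and Lemma \ref{normal} gives $\rho=\rho_0$. \qed

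\section{Rigidity of the period mapping}

To prove Theorem 1(a) we use two standard facts. First, a plurisubharmonic
function on $M$ which is bounded above is constant. Second, by the Schwarz lemma
for the punctured disk, a meridian never has loxodromic monodromy for an
equivariant holomorphic map. Meridians generate $\pi$, because $M$ is Zariski
open in $\C^4$.

Suppose that the monodromy of $g$ factors through $q_\ell$. Then $g$ descends to
$M\times_{M_{0,5}}\widetilde M_{0,5}$. It is bounded on the fibers over
$\widetilde M_{0,5}$, which are Zariski open subsets of $\PP^2$, so it is constant
on them. Thus $g$ itself factors through $q_\ell$.

Now let $g$ be nonconstant. After shrinking the ball we may assume that its image
lies in no hyperplane. We claim that $\rho$ is irreducible. Let $s$ be a local
lift of $g$ to $\C^{n+1}$. There are three cases to exclude.

A nondegenerate invariant subspace gives an invariant splitting $V_0\oplus V'$
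with $V'\ne0$ positive definite. Write $s=s_0+s'$. The function
$\log h(s',s')-\log(-h(s_0,s_0))$ is negative and plurisubharmonic on $M$, hence
constant. Both terms are then pluriharmonic. So $s_0$ can be normalized to be
constant, and then $s'$ is constant too, a contradiction.

A degenerate invariant subspace gives a fixed boundary point. Put it at infinity
in the Siegel model $\operatorname{Im}w>|u|^2$. The meridians preserve the
negative plurisubharmonic function $|u|^2-\operatorname{Im}w$. It is therefore
constant along $g$, and again $g$ is constant.

Finally, if $n=1$ and a pair of boundary points is invariant, use the strip model
$|\operatorname{Im}w|<1$ and the function $(\operatorname{Im}w)^2$. This proves
the claim.

By Theorem 2 it remains to treat the case where $n=4$ and $g$ has the same
monodromy as $f'$, where $f'$ is $f$ or $\bar f$. The distance $\delta=d(f',g)$
is a function on $M$. Restrict it to a line in $\C^4$. It is subharmonic there,
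since both maps are harmonic and $d$ is convex. By the Schwarz lemma it is
$O(\log|\log|t||)$ at each puncture, where $t$ is a local coordinate. So $\delta$
is constant on every line, and hence on $M$.

If $\delta>0$, the Hessian of $d$ vanishes on $(df'(v),dg(v))$ for every tangent
vector $v$. In negative curvature this forces $df'(v)$ to be tangent to the
geodesic joining the two image points. That is impossible, because $df'$ is onto.
So $g=f'$, and $f'=f$ because $g$ is holomorphic. \qed

\section{Boundary components and volume}

We turn to Theorem 1(b). By \cite{ACT2,Na} the space $X=B^4/\Gamma_0$ is smooth,
and $D=X-M$ is a normal crossing divisor with $36$ smooth components $D_\alpha$,
permuted transitively by $W$. The map $B^4\to X$ ramifies to order three along
$D$. The Satake compactification adds finitely many points to $X$. Naruki's
resolution $N$ of it is a normal crossing compactification of $M$.

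Let $\lambda$ be the rational class of the tautological line bundle. It is ample
on the Satake compactification, and $\lambda^4=\vol(f)$ by \cite{Mu}. The
ramification formula gives $K_X+\frac23D=5\lambda$. There is an automorphic form
of weight four whose divisor is $\HH$ with multiplicity one \cite{AF}, so
$\frac13D=4\lambda$. The normal bundle of a mirror in the ball is dual to the
tautological bundle, up to a flat factor. Therefore
\[
D=12\lambda,\qquad K_X+D=9\lambda,\qquad D_\alpha|_{D_\alpha}=-3\lambda .
\]
For $c\in H^2(X,\R)$ put
\[
\deg c=\frac{c\cdot\lambda^3}{\lambda^4},\qquad
\deg_\alpha c=\frac{c\cdot D_\alpha\cdot\lambda^2}{D_\alpha\cdot\lambda^3}.
\]
These numbers are computed on general complete intersection curves, which are
compact curves in $X$. The relations above show that $\deg$ is the mean of the
$36$ functions $\deg_\alpha$, that $\deg D_\alpha=\frac13$, and that
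$\deg_\alpha D_\alpha=-3$. Also $\deg_\alpha D_\beta\ge0$ for $\beta\ne\alpha$.

We may assume that $g$ has generic rank four and that its image lies in no
hyperplane. By the Schwarz lemma, $g^*\omega$ is bounded near $N-M$ by a multiple
of the Poincaré metric of a punctured polydisk. Its extension by zero is thus a
closed positive current $T$ on $N$ with zero Lelong numbers. Put $d=\deg T$ and
$d_\alpha=\deg_\alpha T$.

Write $(g^*\omega)^4=e^\phi\,\theta\wedge\bar\theta$, where $\theta$ is a local
generator of $K_X+D$. Where $g$ is an immersion, the Gauss equation gives
$dd^c\phi\ge5g^*\omega$, with equality exactly where the second fundamental form
vanishes. The function $\phi$ is locally bounded above, so it extends to a
plurisubharmonic function across $D$ and across the locus where $g$ drops rank.
Hence
\begin{equation}\label{ric}
9\lambda=5[T]+\sum_\alpha b_\alpha D_\alpha+[\Theta],
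\end{equation}
where $b_\alpha\ge0$ is the coefficient of $D_\alpha$ in the current $dd^c\phi$,
and $\Theta$ is a closed positive current with no mass on $D$. For $g=f$ one has
$b_\alpha=\frac13$ and $d_\alpha=1$. The next lemma says that a smaller cone
angle forces a smaller degree along the boundary.

\begin{lemma}\label{angle}
For every $\alpha$ one has $d_\alpha\le3b_\alpha$.
\end{lemma}

\begin{proof}
Let $U$ be a tubular neighborhood of $D_\alpha$, compatible with the other
components of $D$. The meridian $\tau$ of $D_\alpha$ is central in $\pi_1(U-D)$.
In a chart where $D$ is $z_1\cdots z_k=0$, and for bounded arguments of the $z_i$,
the Schwarz lemma bounds the distance of $g$ from a fixed point by
$O(\sum\log|\log|z_i||)$. A plurisubharmonic function with such an upper bound
extends across $D$: add $\epsilon\sum\log|z_i|$, apply the maximum principle, and
let $\epsilon\to0$.

Suppose first that $\rho(\tau)$ is parabolic, with fixed point $\C\xi$. Its
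centralizer fixes $\C\xi$ and contains no loxodromic element. So the Busemann
function
\[
\log|h(s,\xi)|^2-\log(-h(s,s))
\]
is well defined on $U-D$. It is a potential for $g^*\omega$, and its absolute
value satisfies the bound above. It is therefore a potential for $T$ on $U$, and
$d_\alpha=0$.

Otherwise $\rho(\tau)$ is elliptic or trivial. Choose coordinates on the ball in
which it is diagonal. Near a general point of $D_\alpha=\{z=0\}$, the Riemann
extension theorem gives $g_j=z^{\beta_j}u_j$, where $\beta_j\ge0$ and $u_j$ is
holomorphic and not divisible by $z$. Thus $|g|^2$ extends continuously, and it
stays less than $1$ by the maximum principle. So $T$ has a bounded potential
there, and $e^\phi$ is comparable to the sum of the squared moduli of the
$4\times4$ minors of
\[
(z\partial_zg_j,\ \partial_2g_j,\ \partial_3g_j,\ \partial_4g_j)_j .
\]
Each nonzero minor is a power of $z$ times a holomorphic function not divisible by
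$z$, and $b_\alpha$ is the least exponent which occurs. It follows that $\Theta$
has a bounded potential near a general point of $D_\alpha$. We can therefore
restrict it to a general curve in $D_\alpha$, and $\deg_\alpha\Theta\ge0$. Applying
$\deg_\alpha$ to \eqref{ric} gives $5d_\alpha\le9+3b_\alpha$. This proves the lemma
if $b_\alpha\ge1$.

Suppose that $b_\alpha<1$. A minor which involves only integral $\beta_j$ is
divisible by $z$. So some $\beta_j$ is not an integer, and the least such, $\nu$,
satisfies $\nu\le b_\alpha$. Let $s'$ be the component of $s$ orthogonal to the
fixed subball of $\rho(\tau)$. The function
\[
\Psi=\log h(s',s')-\log(-h(s,s))
\]
is well defined on $U-D$ and satisfies $dd^c\Psi\ge g^*\omega$. It obeys the upper
bound above, so it extends to $U$. Near a general point of $D_\alpha$ the
difference $\Psi-\nu\log|z|^2$ is bounded. So $dd^c\Psi-T-\nu[D_\alpha]$ is a
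closed positive current on $U$ with bounded potential at such points. Applying
$\deg_\alpha$ gives $-d_\alpha+3\nu\ge0$, and hence $d_\alpha\le3b_\alpha$.
\end{proof}

By the lemma, $\sum b_\alpha\ge\frac13\sum d_\alpha=12d$. Applying $\deg$ to
\eqref{ric}, we find
\[
9=5d+\tfrac13\sum b_\alpha+\deg\Theta\ \ge\ 9d+\deg\Theta .
\]
So $d\le1$. A closed positive current with zero Lelong numbers has nef class
\cite{De}, and then $\int_MT^4\le[T]^4$ by \cite{Bo}. The Khovanskii--Teissier
inequality for the nef classes $[T]$ and $\lambda$ on $N$ now gives
\[
\vol(g)\le[T]^4\le\frac{([T]\cdot\lambda^3)^4}{(\lambda^4)^3}
=d^4\vol(f)\le\vol(f).
\]

If equality holds, then $d=1$ and $\deg\Theta=0$. Complete intersection curves
pass through every point of $M$ in every direction, so $\Theta$ vanishes wherever
$g$ is an immersion. The second fundamental form is then zero, and the image of
$g$ lies in a totally geodesic $B^4$. Part (a) identifies $g$ with $f$. The
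converse is clear. \qed

\section{Construction of period mappings to the five-ball}

It remains to prove Theorem 1(c). On a marked cubic surface $S$, let $E_i$ be the
exceptional curves, let $Q_i$ be the transform of the conic which omits $p_i$, and
let $\ell_{12}$ be the transform of the line $p_1p_2$. Put
\[
Y=(Q_1+Q_2+Q_3)+(\ell_{12}+E_3+E_4+E_5+E_6).
\]
The lines within each bracket are disjoint. So $Y$ has normal crossings for every
$S$, even when $S$ has Eckardt points. It has $5+5+3=13$ nodes, and
$\chi(S-Y)=9-16+13=6$. Contracting the second bracket gives $\PP^1\times\PP^1$ and
identifies $S-Y$ with the complement of an ample curve. So $S-Y$ is affine.

Let $u=2e_0-e_1-e_2$. One checks that $K_S+Y-u=Q_3$, and that
\[
u=x(Q_1+Q_2)+(1-3x)Q_3+2x(\ell_{12}+E_3)+(1-x)(E_4+E_5+E_6)
\]
in $H^2(S,\R)$. For $0<x<1/3$ all these coefficients lie strictly between $0$ and
$1$. They are the residues of a logarithmic connection on $\OO(-u)$, which is the
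canonical extension of a unitary rank one local system $\LL$ on $S-Y$.

No local monodromy of $\LL$ is trivial, so its cohomology agrees with its
compactly supported cohomology. Since $S-Y$ is affine, this cohomology lies in
degree two and has dimension six. By \cite{Ti} it carries a polarized complex
Hodge structure with
\[
H^{p,q}=H^q\bigl(S,\Omega^p(\log Y)(-u)\bigr).
\]
Here $H^{2,0}=H^0(\OO(Q_3))$ has dimension one. The space $H^{0,2}$ is dual to
$H^0(K_S+u)$, which is zero. So the hermitian intersection form, with the
appropriate sign, has signature $(5,1)$, and $H^{2,0}$ is a negative line. The
family of pairs $(S,Y)$ is topologically locally trivial over $M$, and $\LL$ has
only scalar automorphisms. The spaces $\PP H^2(S-Y,\LL)$ therefore form a flat
bundle, and $H^{2,0}$ defines an equivariant holomorphic map $g_x:\tM\to B^5$.

To see that $g_x$ is an immersion, put $\mathcal T=T_S(-\log Y)$. The components
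of $Y$ have normal bundle $\OO(-1)$, so the tangent space of $M$ is
$H^1(T_S)=H^1(\mathcal T)$. The differential of $g_x$ is contraction with a
generator of $H^{2,0}$. Since $\Omega^1(\log Y)(-u)=\mathcal T(Q_3)$, it is the
natural map $H^1(\mathcal T)\to H^1(\mathcal T(Q_3))$. Its kernel is a quotient of
$H^0(\mathcal T(Q_3)|_{Q_3})$. Now $Q_3$ meets the rest of $Y$ in three points, so
$\mathcal T|_{Q_3}$ is an extension of $\OO(-1)$ by $\OO$. After twisting by
$\OO(Q_3)|_{Q_3}=\OO(-1)$ it has no sections. Hence $dg_x$ is injective everywhere.

Finally we compute one monodromy transformation. Let $p_2,p_3,p_4$ become
collinear in a general one-parameter family. The blown up surfaces stay smooth,
and the only change in $Y$ is that $Q_1$ acquires a node, away from the other
components. Near the node $Q_1$ has equation $vw=t$. The monodromy $\tau$ is
supported in a small ball about the node.

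The complement of $Q_1$ in this ball is Stein, with fundamental group $\mathbb Z$
and Euler characteristic $1$. Its twisted homology thus has rank one, and
$\tau-1$ has rank at most one. A generator of $H^{2,0}$ is locally a unit times
$(t-vw)^{x-1}dv\wedge dw$. For $t>0$, its integral over the vanishing disk
$\{w=\bar v,\ |v|^2<t\}$ is $t^x$ times a holomorphic unit. So this locally finite
cycle is nonzero in homology, and monodromy multiplies it by $e^{2\pi ix}$. Up to a
common scalar and an orientation convention, the eigenvalues of $\tau$ are
therefore
\[
e^{2\pi ix},\ 1,\ 1,\ 1,\ 1,\ 1 .
\]

If the image of $g_x$ lay in a hyperplane, part (a) would show that $\tau$ acts on
that hyperplane as a scalar times a reflection of order three. This is
incompatible with $0<x<1/3$. So the image spans, $g_x$ determines its monodromy,
and the eigenvalues of $\tau$ determine $x$. \qed

\section{The corollaries}

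A metric as in (1), suitably scaled, has an equivariant developing map
$\tM\to B^4$. This map is a local biholomorphism, so it cannot factor through the
surface $M_{0,5}$. By Theorem 1(a) it is $f$, up to an automorphism of the ball.

A map as in (2) lifts to an equivariant map of rank at least three. The lift is
therefore $A\circ f$ for some $A\in PU(4,1)$, and equivariance gives
$A\Gamma_0A^{-1}\subset\Lambda$.

For (3), suppose that $g$ is equivariant for the orbifold fundamental group of
$M/W$ and factors through one $q_\ell$. Then it factors through all of them. It is
thus unchanged when any one of the points $p_i$ moves, and so it is constant.
Theorem 1(a) now gives the result.

\end{document}
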